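\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}[te]{Proposition}
\newtheorem{lem}[te]{Lemma}
\newtheorem{co}[te]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\cZ}{\mathcal Z}
\newcommand{\Lab}{\operatorname{Lab}}\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\gp}[1]{\langle #1\rangle}

\title[Elementary equivalence of amalgams]{Elementary equivalence of amalgams over hyperbolically embedded subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

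\begin{abstract}
We prove that elementary equivalence is preserved by amalgamated products and HNN extensions over finite groups. More generally, we prove that if $H$ is hyperbolically embedded in $G$, then $G\ast_HP$ is an elementary subgroup of $G\ast_HQ$ whenever $P$ is an elementary subgroup of $Q$ containing $H$.
\end{abstract}
\maketitle

\section{Introduction}

Two groups are \emph{elementarily equivalent} if no first-order sentence tells them apart. A subgroup $P$ of $Q$ is \emph{elementary}, written $P\preceq Q$, if the same holds for sentences with parameters in $P$. We study how these notions behave under amalgamation. Already for graphs of finite groups, the first-order theory is sensitive to the way the vertex groups are glued: Andr\'e classified their fundamental groups up to $\forall\exists$-equivalence \cite{And19}, and showed that the co-Hopfian ones are distinguished from one another by their theories \cite{And21}. Our first result allows arbitrary vertex groups. It says that their theories, together with the gluing data, are all that first-order logic can see.

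\begin{te}\label{graphs}
Consider two graphs of groups with the same finite underlying graph and the same finite edge groups. Suppose that, at every vertex, the two vertex groups are elementarily equivalent in the language with constants for the elements of the incident edge groups. Then the two fundamental groups are elementarily equivalent.
\end{te}

For free products this is a question of Vaught, arising from his work with Feferman on direct products \cite{FV59}. It was answered by Sela \cite[Theorem 7.1]{Sel10}. The constants cannot be omitted. For instance, the double of $\mathbb Z/4\mathbb Z\times\mathbb Z/2\mathbb Z$ along a subgroup of order two has a unique central involution, which is a square or not according to the subgroup chosen.

We deduce Theorem \ref{graphs} from a statement about \emph{hyperbolically embedded} subgroups, in the sense of Dahmani, Guirardel and Osin \cite{DGO17} (see paragraph \ref{hypemb}). Examples are the finite subgroups of any group, the peripheral subgroups of a relatively hyperbolic group, the almost malnormal quasiconvex subgroups of a hyperbolic group, and the maximal virtually cyclic subgroup containing a pseudo-Anosov mapping class or a fully irreducible element of $\mathrm{Out}(F_n)$. Here is our main result.

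\begin{te}\label{main}
Let $H$ be a hyperbolically embedded subgroup of a group $G$, and let $H\leq P\preceq Q$. Then $G\ast_HP\preceq G\ast_HQ$. In particular, $G\preceq G\ast_HQ$ whenever $H\preceq Q$.
\end{te}

The groups may have torsion, and need not be finitely generated or equationally Noetherian. For example, if $\gp u$ is an infinite cyclic hyperbolically embedded subgroup of any group $G$, then $G\preceq G\ast_{\gp u}(\gp u\times\mathbb Q)$.

\begin{co}\label{equiv}
Let $H$ be hyperbolically embedded in $G$, and let $P$ and $P'$ be groups containing $H$.
\begin{enumerate}
\item If $P$ and $P'$ are elementarily equivalent over $H$, then $G\ast_HP$ and $G\ast_HP'$ are elementarily equivalent over $G$.
\item Two tuples with the same type over $H$ in $P$ have the same type over $G$ in $G\ast_HP$.
\end{enumerate}
\end{co}

Apart from Sela's theorem, the closest results we know concern formulas with few quantifiers. Andr\'e \cite{And19} proved that certain enlargements of virtually cyclic subgroups preserve the $\forall\exists$-theory of a hyperbolic group. Andr\'e and Fruchter \cite{AF22} proved that an acylindrically hyperbolic group is $\exists\forall\exists$-elementarily embedded in the HNN extension that centralises its maximal finite normal subgroup. The analogue of Vaught's question for graph products, raised in \cite{CKN21}, is not covered by our results.

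We do not use Makanin--Razborov diagrams, quantifier elimination, or the solution of Tarski's problem \cite{Sel06,KM06}. An element of $G$ is represented by a path, and we insert free letters along this path. The main step, Theorem \ref{cert}, shows that this does not change the truth of a given formula, provided that boundedly many orbits of edges are avoided and that the insertion respects a graph of bounded complexity. It follows that a formula only involves boundedly many syllables from the hyperbolically embedded subgroup.

Several ideas come from elsewhere. Trading long words for free letters goes back to Merzlyakov \cite{Mer66} and Sacerdote \cite{Sac73}. Our lifts are modelled on the canonical representatives of Rips and Sela \cite{RS95} and on the quasi-cocycles of Hull and Osin \cite{HO13}, and they are built from the standard paths of Bestvina, Bromberg, Fujiwara and Sisto \cite{BBFS19}. We use Stallings folds \cite{Sta83}, with a weighted count in the spirit of Linnell \cite{Lin83}. Lemma \ref{split} is a uniform relative of Takahasi's theorem \cite{Tak51}, and it takes the place of Sela's bound on the number of rigid solutions \cite{Sel05}.

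\section{Preliminaries}

\subsection{Model theory}
We use the Tarski--Vaught test and the following standard facts, for which we refer to \cite{Hod93}.
\begin{itemize}
\item[(M1)] Groups that are elementarily equivalent over a common subgroup have a common elementary extension over it.
\item[(M2)] An elementary extension of $P$ embeds elementarily over $P$ in an ultrapower of $P$.
\item[(M3)] Suppose that a group is one sort of a larger structure, and that two tuples have the same type in this group over some set of parameters. Then, after passing to an elementary extension of the larger structure, some automorphism of the group fixes the parameters and sends one tuple to the other.
\end{itemize}

\subsection{Hyperbolically embedded subgroups}\label{hypemb}
Let $P\leq G$, and let $X=X^{-1}$ generate $G$ together with $P$. Let $\Cay$ be the Cayley graph for $X\sqcup(P\setminus\{1\})$. For $u,v$ in a left coset $Y$ of $P$, let $\hat d(u,v)\in[0,\infty]$ be the least length of a path from $u$ to $v$ that uses no $P$-edge of $Y$. The subgroup $P$ is \emph{hyperbolically embedded} if, for some $X$, the graph $\Cay$ is hyperbolic and the $\hat d$-balls of finite radius are finite.

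\begin{lem}\label{enlarge}
If $H$ is hyperbolically embedded in $G$ and $H\leq P$, then $P$ is hyperbolically embedded in $G\ast_HP$.
\end{lem}

\begin{proof}
Keep the same set $X$. Replacing the complete graph on each coset by a cone does not change quasi-isometry types. After this change, the graph of $G\ast_HP$ is a tree of copies of the graph of $G$, glued at cone points, so it is hyperbolic.

A path from $1$ to $p\in P$ that avoids the $P$-edges of the coset $P$ stays in one branch of this tree, so $p\in H$. Each of its excursions out of $G$ begins and ends in one coset $gH\neq H$, and can be replaced by at most one edge. Hence the new $\hat d$-balls are contained in the old ones.
\end{proof}

From now on, and until paragraph \ref{last}, $P$ is an infinite proper hyperbolically embedded subgroup of $G$. All bounds may depend on the pair $(G,P)$.

For a coset $Y$, let $\pr_Y$ denote nearest point projection to $Y$ in $\Cay$. By the isolated component lemma \cite[Lemma 2.4]{HO13}, applied to quadrilaterals, there is $D>0$ with the following property.
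\begin{itemize}
\item[$(*)$] If a geodesic from $g$ to $h$ has no $P$-edge in $Y$, then $\hat d(u,v)\leq D$ for all $u\in\pr_Y(g)$ and $v\in\pr_Y(h)$. If it has a $P$-edge $(u,v)$ in $Y$, then $u\in\pr_Y(g)$ and $v\in\pr_Y(h)$.
\end{itemize}
Thus $\pr_Y(Z)$ has diameter at most $D$ for cosets $Z\neq Y$. If $\pr_Y(Z)\cup\pr_Y(Z')$ has diameter greater than $3D$, then every geodesic from $Z'$ to $Z$ has a $P$-edge in $Y$. There are therefore finitely many such $Y$, and for each of them $\pr_Z(Y)$ meets $\pr_Z(Z')$. These are the projection axioms of \cite[Section 4]{BBFS19}, with $\theta=3D$, for the metrics $\min(\hat d,100\theta)$.

By \cite[Theorem 4.1 and Lemma 4.13]{BBFS19}, there are equivariant non-empty sets $\pi_Y(Z)$, contained in the $\theta$-neighbourhood of $\pr_Y(Z)$, which satisfy the strong projection axioms. In particular, writing $d_Y(Z,Z')$ for the diameter of $\pi_Y(Z)\cup\pi_Y(Z')$, the inequality $d_Y(Z,Z')>11\theta$ implies $\pi_{Z'}(Z)=\pi_{Z'}(Y)$.

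Put $\Theta=33\theta$. Call distinct cosets $Z,Z'$ \emph{adjacent} if no $Y$ has $d_Y(Z,Z')>\Theta$. A \emph{chain} is a sequence of cosets $Y_0,\dots,Y_k$, with consecutive terms distinct, such that $d_{Y_j}(Y_{j-1},Y_{j+1})>\Theta$ for $0<j<k$. Proposition 2.3 and Lemmas 2.4, 3.1 and 3.6 of \cite{BBFS19} give the following.
\begin{itemize}
\item[(B1)] The terms of a chain are distinct, and $\pi_{Y_j}(Y_0)=\pi_{Y_j}(Y_{j-1})$ for $j\geq1$.
\item[(B2)] Any $Z,Z'$ are joined by a unique chain whose consecutive terms are adjacent. Its inner terms are the $Y$ with $d_Y(Z,Z')>\Theta$.
\item[(B3)] In a triangle of such chains, the inner terms of one side consist of an initial segment shared with the second side, at most two further terms, and a terminal segment shared with the third side.
\end{itemize}

\subsection{Path systems}
A \emph{path system} is a graph with an action of $G$ and an embedded \emph{standard path} $[p,q]$ between any two vertices, such that the following hold for some integer $b$.
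\begin{itemize}
\item[(S1)] Translates, reverses and subpaths of standard paths are standard.
\item[(S2)] The path $[p,r]$ consists of an initial segment of $[p,q]$, at most $b$ edges, and a terminal segment of $[q,r]$.
\end{itemize}

\begin{lem}\label{thin}
\begin{enumerate}
\item Suppose that $[p,q][q,r]$ does not backtrack at $q$. Then $[p,r]$ is obtained from it by replacing the part within $b$ edges of $q$ with a standard path.
\item Let $\gamma,\delta,\gamma'$ be consecutive standard paths. The standard path with the same endpoints as $\gamma\delta\gamma'$ begins with all of $\gamma$, except for a terminal segment having at most $2b$ edges outside $\delta\cup\gamma'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $p',r'$ be the ends of the part in question. By (S2), applied to $[p,q]$ and to $[r,q]$, the path $[p,r]$ begins with $[p,p']$ and ends with $[r',r]$. If $r'$ came strictly before $p'$, then $[r',q]$ would lie on both $[p,q]$ and $[r,q]$, which is excluded.

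(2) Apply (S2) to $\gamma$, and then to the standard path with the same endpoints as $\gamma\delta$.
\end{proof}

The next proposition contains all the geometry that we need. We write $Z(C)$ for the centraliser of $C$ in $G$.

\begin{prop}\label{geometry}
There are a path system $\cX$ with a base vertex $o$, a finite set $B=B^{-1}\subset P$, and finite sets $\Lab(p,q)\subset P$ of \emph{labels}, with the following properties.
\begin{itemize}
\item[(X1)] Vertex stabilisers have order at most some $n$.
\item[(X2)] An edge path is standard if all its subpaths of length two are standard.
\item[(X3)] For each vertex $p$ there is an infinite set $H_p\subset Z(G_p)$ such that the paths $[p,hp]$, $h\in H_p$, are non-trivial and of bounded length, and $[p,hp][hp,hh'p]$ is standard for all $h,h'\in H_p$.
\item[(X4)] We have $\Lab(gp,gq)=\Lab(p,q)=\Lab(q,p)^{-1}$ and $\Lab(p,r)\subset\Lab(p,q)\Lab(q,r)$. An edge has boundedly many labels. Outside $B$, the labels of $(p,q)$ are those of the edges of $[p,q]$.
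\item[(X5)] If $\Sigma$ consists of $1$ and the $P$-letters of a geodesic word for $g$, then $\Lab(o,go)\subset B\Sigma B$ and $\Sigma\subset B\Lab(o,go)B$.
\item[(X6)] There is a finite set $\cC_0$ of subgroups such that every triple $(C,p,q)$, with $C$ fixing $p$ and $q$, has a translate for which $C\in\cC_0$, $\Lab(o,p)\subset B$, and $\Lab(o,cq)\subset B$ for some $c\in Z(C)$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Flags.} A \emph{flag} is a pair $(Y,\alpha)$ with $\alpha=\pi_Y(Z)$ for some $Z$. The sets $\alpha$ have bounded diameter, so there are finitely many orbits of flags, and their stabilisers have order at most some $n$. Join distinct flags $(Y,\alpha)$ and $(Y,\beta)$ by an \emph{inner} edge, called \emph{large} if $\alpha\cup\beta$ has diameter greater than $\Theta$. For adjacent $Y,Z$, join $(Y,\pi_Y(Z))$ to $(Z,\pi_Z(Y))$ by an \emph{outer} edge.

Call a path standard if inner and outer edges alternate and every inner edge, other than the first and last edges of the path, is large. By (B1)--(B3) this is a path system. Two standard paths that overlap in at least two edges combine to a standard path. No element of $G$ reverses a standard path of positive even length.

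There are finitely many orbits of pairs $(C,p)$ in which the subgroup $C$ fixes the flag $p$. Hence $Z(C)$ has finitely many orbits on the flags fixed by $C$. Call $C$ \emph{rich} if it fixes pointwise edges from infinitely many $G$-orbits. In this case there are $C$-fixed flags $p_1,p_2$ such that $p_1$ is adjacent to $hp_2$ for infinitely many $h\in Z(C)$. Using (S2), we obtain a constant $\ell_0$ such that, for every rich $C$ and all $C$-fixed flags $p,q$, infinitely many $h\in Z(C)$ satisfy $|[p,hq]|\leq\ell_0$. Put $\ell=\ell_0+2b$. The edges fixed by some subgroup that is not rich form finitely many orbits; call them \emph{exceptional}.

\emph{Markers.} A standard path is \emph{good} if its length is even and lies between $4$ and $4+2n\ell$, its stabiliser $C$ is rich, and it extends by $\ell$ edges at each end to a standard path fixed by $C$. A \emph{marker} is an unoriented good path with no proper good subpath. Its middle flag is its \emph{centre} $m(\cdot)$.

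Consider a non-exceptional edge of a standard path, at distance more than $2+n\ell$ from the ends. Among the subpaths of radius $2+k\ell$, $0\leq k\leq n$, around one of its endpoints, two consecutive ones have the same stabiliser. The smaller of the two is good, so the path contains a marker. Such paths exist, because $P$ is infinite and proper: alternate outer edges with large non-exceptional inner edges.

The vertices of $\cX$ are the markers, so (X1) holds. The \emph{carrier} of distinct markers $p,q$ is $[m(p),m(q)]$, extended by the other half of $p$ if its first edge belongs to $p$, and likewise at $q$. It is a standard path. Let $[p,q]$ be the sequence consisting of $p$, the markers on the carrier centred strictly between $m(p)$ and $m(q)$, and $q$. The edges of $\cX$ are the sequences with two terms.

Markers on a standard path are never nested, so they are ordered in the same way by their centres and by either endpoint. If $r$ is an inner term of $[p,q]$, the carrier of $p,r$ is the initial part of that of $p,q$ which ends with $r$. This gives (S1). If all consecutive triples of a sequence are standard, then consecutive carriers overlap along markers and combine to the carrier of the two ends. This gives (X2). If $[m(p),m(q)]$ and $[m(p),m(r)]$ share an initial segment, their carriers contain the same markers up to a bounded distance from the end of this segment. This gives (S2), with a larger constant.

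For (X3), extend the marker $p$ by $\ell$ edges at each end to a standard path $\gamma$ fixed by $G_p$. For infinitely many $h\in Z(G_p)$, the end of $\gamma$ is joined to the start of $h\gamma$ by a standard path of length at most $\ell_0$. For all but finitely many of these, $\gamma$ and $h\gamma$ have no common edge. By Lemma \ref{thin}(2), the standard path from the start of $\gamma$ to the end of $h\gamma$ then runs through $p$ and $hp$ in this order, and it has bounded length. Two such paths combine along $hp$.

\emph{Labels.} For a flag $p=(Y,\alpha)$, put $\pi_Y(p)=\alpha$, and $\pi_Z(p)=\pi_Z(Y)$ for $Z\neq Y$. Define
\[\Lab(p,q)=\{1\}\cup\bigcup_Z\pi_Z(p)^{-1}\pi_Z(q),\]
and define the labels of a pair of markers to be those of their centres. Choose $o$ with centre $(P,\alpha)$, where $1\in\alpha$, and let $B$ be a large $\hat d$-ball about $1$.

By (B1) and (B2), the labels outside $B$ of two flags come exactly from the sets $\alpha^{-1}\beta$ of the inner edges between them. If $p,q$ are adjacent in $\cX$, then $[m(p),m(q)]$ contains no marker, so all but boundedly many of its edges are exceptional. This proves (X4). Property (X5) follows from $(*)$. Property (X6) follows from the finiteness statements about pairs $(C,p)$, after adding finitely many elements to $B$.
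\end{proof}

We write $b$ from now on for the constant of $\cX$. For a subset or a tuple $Y$ of $G$, put $\|Y\|=|\bigcup_{g\in Y}\Lab(o,go)|$.

\section{Free letters and equivariant graphs}

\subsection{Alphabets}
Let $\cC$ be the family of intersections of one or more vertex stabilisers of $\cX$. An \emph{alphabet} is a $G$-set $\cA$ with stabilisers in $\cC$. Put
\[G[\cA]=F(\cA)\rtimes G.\]
This is the multiple HNN extension of $G$ with one stable letter $z$, centralising $G_z$, for each orbit representative $z$.

Fix an alphabet $\cV$ with countably infinitely many orbits for each conjugacy class in $\cC$. A tuple $u$ in $G[\cA]$ involves finitely many orbits of letters. Embed them in $\cV$, and write $\models\varphi(u)$ if the image of $u$ satisfies the formula $\varphi$ in $G[\cV]$. Two embeddings differ by an automorphism, so the choice does not matter.

\subsection{Graphs and folds}
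A \emph{$G$-graph} is a connected graph $\Gamma$ on which $G$ acts without inversions and with finitely many orbits of edges, fixing a base vertex $*$. We require edge stabilisers to lie in $\cC$, and vertex stabilisers to lie in $\cC\cup\{G\}$. Subgraphs are understood to be connected, invariant, and to contain $*$.

Give an edge or vertex $s$ the weight $w(s)=4^{-|G_s|}$, or $4^{-n-1}$ if $G_s=G$. The \emph{complexity} of $\Gamma$ is
\[\kappa(\Gamma)=\sum_e w(e)-\sum_{v\neq *}w(v),\]
where the sums run over orbits. It is a multiple of $4^{-n-1}$. It is non-negative, as one sees by matching each vertex with an edge leading towards $*$. It is additive under wedge sums, and $\kappa(\Gamma/A)=\kappa(\Gamma)-\kappa(A)$ for a subgraph $A$.

A vertex $v\neq*$ is \emph{regular} if it has valence two and $G_v$ fixes both edges. Other vertices are \emph{special}, and they cut $\Gamma$ into \emph{arcs}. The edges of an arc lie in distinct orbits and have the same stabiliser. If $v\neq *$ is special and is not a leaf, then $w(v)$ is at most a third of the total weight of the $G_v$-orbits of oriented edges leaving $v$. Summing, we see that a $G$-graph without leaves has at most $3\cdot4^n\kappa(\Gamma)$ orbits of arcs.

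With an invariant orientation, the edges of $\Gamma$ form an alphabet $\cE(\Gamma)$. For a tuple $u$ in $\pi_1(\Gamma)\rtimes G\leq G[\cE(\Gamma)]$, we write $\Gamma\models\varphi(u)$ for $\models\varphi(u)$. An equivariant homomorphism $\pi_1(\Gamma)\to\pi_1(\Gamma')$ is \emph{faithful} if it is the restriction of an equivariant isomorphism
\[F(\cE(\Gamma)\sqcup\cV)\longrightarrow F(\cE(\Gamma')\sqcup\cV).\]
A faithful map is injective and preserves the truth of all formulas. Inclusions of subgraphs and subdivisions are faithful. So are \emph{slides}, in which the orbit of $e$ is replaced by the orbit of a new edge parallel to a path $heh'$, where $h$ and $h'$ are fixed by $G_e$ and avoid $Ge$. Subdivisions and slides preserve $\kappa$.

A \emph{labelled graph} is a $G$-graph whose oriented edges carry elements of some $F(\cA)$, equivariantly and compatibly with reversal. We write $\gp\Gamma\leq F(\cA)$ for the group of words read along loops at $*$. The \emph{rose} on a finite list of non-trivial words has one vertex, and one loop for each translate of each word. A labelled graph is \emph{folded} if it has no leaves, each edge carries one letter, and distinct edges with the same origin carry distinct signed letters. In this case we identify $\gp\Gamma$ with $\pi_1(\Gamma)$.

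\begin{lem}\label{fold}
For every labelled graph $\Gamma$ there are a folded graph $J$ with $\kappa(J)\leq\kappa(\Gamma)$ and an equivariant map $\pi_1(\Gamma)\to\pi_1(J)$ preserving the words read. If $\kappa(J)=\kappa(\Gamma)$, this map is faithful.
\end{lem}

We say that $J$ is obtained by \emph{folding} $\Gamma$.

\begin{proof}
To \emph{collapse} an edge $e$ from $v_1$ to $v_2$, contract each component of $Ge$ to a point. Then identify translates of the new vertex $v$, so as to enlarge its stabiliser to the smallest member of $\cC\cup\{G\}$ containing it. There are three cases.
\begin{itemize}
\item If $v_1,v_2$ are in one orbit, $\kappa$ changes by $w(v_1)-w(e)-w(v)<0$.
\item If they are in distinct orbits and both stabilisers are larger than $G_e$, it changes by $w(v_1)+w(v_2)-w(e)-w(v)<0$.
\item Otherwise we may assume that $G_{v_1}=G_e$. Slide the other edges at $v_1$ across $e$, and delete the resulting leaf. This shows that the collapse is faithful and preserves $\kappa$.
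\end{itemize}

Now subdivide $\Gamma$ so that each edge carries at most one letter, and collapse the edges carrying none. Suppose that several edges leaving $v$ carry the same letter $a$. Attach at $v$ a new edge ending in a leaf, with letter $a$ and stabiliser $G_v\cap G_a\in\cC$, together with its translates. This is faithful and preserves $\kappa$. Slide the old edges across the new one, so that they carry the trivial word, and collapse them. The total weight of the edges decreases, so the process terminates. Finally, delete leaves.
\end{proof}

\subsection{Lifts}
Let $\cW$ be the alphabet of half-edges of $\cX$, each oriented from its vertex to its midpoint. A \emph{class} is an orbit of unoriented edges of $\cX$, and a half-edge has the class of its edge. For a set $S$ of classes, the homomorphism $r_S$ \emph{kills} the letters with class in $S$ and fixes all other letters. We also apply it to the words carried by a labelled graph.

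A \emph{located alphabet} is an alphabet $\cU$, containing a copy of $\cV$, with two equivariant maps $z\mapsto z^\pm$ to the vertices of $\cX$. Such maps exist on any alphabet. We view $z$ as an additional edge from $z^-$ to $z^+$. A \emph{path} will be an edge path in the graph with edge set $\cU\sqcup\cW$, and we identify it with its word.

A \emph{turn} is a pair of consecutive letters. It is \emph{illegal} if it is a backtrack, or if it consists of two half-edges at a vertex of $\cX$ whose edges do not form a standard path. A path between vertices of $\cX$ is \emph{taut} if it has no illegal turn. By (X2), a taut path is determined by its endpoints and its letters in $\cU$.

For $u=z_1\cdots z_k\,g\in G[\cU]$, with $z_1\cdots z_k$ reduced in $\cU^{\pm1}$, let
\[\tilde u=[o,z_1^-]\,z_1\,[z_1^+,z_2^-]\cdots z_k\,[z_k^+,go],\qquad f_S(u)=r_S(\tilde u)\,g\in G[\cU\sqcup\cW].\]
The path $\tilde u$ is taut. We use the same notation for tuples.

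\begin{lem}\label{taut}
\begin{enumerate}
\item Deleting the letters of some classes from a taut path leaves a reduced word. The subpath between two consecutive surviving letters depends only on these letters.
\item For $u,v\in G[\cU]$ there is a set $S$ of boundedly many classes such that $f_S(uv)=f_S(u)f_S(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
The first point holds because standard paths are embedded and determined by their endpoints. For the second, concatenate $\tilde u$ with the appropriate translate of $\tilde v$ and remove backtracking. At most one illegal turn remains, and Lemma \ref{thin}(1) applies to it.
\end{proof}

\section{A property of graphs of bounded complexity}

In this section $x$ is a tuple in $G[\cU]$, and $\Xi$ is the set of translates of the paths in $\tilde x$. No bound depends on $\cU$ or on the entries of $x$.

\subsection{Stages}

\begin{de}
A \emph{stage} $(\Lambda,S)$ consists of a finite set $S$ of classes and a folded graph $\Lambda$ in which the words $r_S(\xi)$, $\xi\in\Xi$, are read along loops at $*$ that cover $\Lambda$. Its \emph{size} is $|S|+\kappa(\Lambda)$. A stage $(\Lambda',S')$ is \emph{above} it if $S\subset S'$ and $r_{S'}\gp\Lambda\subset\gp{\Lambda'}$.
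\end{de}

A \emph{position} is an end of one of the words $r_S(\xi)$, or a place between two of its consecutive letters. It has an image in $\Lambda$. If $J$ is folded and $r_T\gp\Lambda\subset\gp J$ for some set $T$ of classes, a position also has an image in $J$, by Lemma \ref{taut}(1). This depends only on its image in $\Lambda$, since vertices of $J$ are cosets of $\gp J$.

Suppose that $S\subset S'$ and $r_{S'}\gp\Lambda\subset r_{S'}\gp\Gamma$ for some labelled graph $\Gamma$. Fold $r_{S'}\Gamma$ and keep the part covered by $\Xi$. The result is a stage above $(\Lambda,S)$, of complexity at most $\kappa(\Gamma)$. We call it the stage \emph{generated} by $\Gamma$ and $S'$.

\begin{lem}\label{straight}
Given a stage $(\Lambda,S)$ and an integer $m$, there is a set of classes $S^*\supset S$, of cardinality bounded in terms of $m$ and the size, with the following property. Let $\gamma$ be a path between vertices of $\cX$ with at most $m$ illegal turns, such that $r_S(\gamma)\in\gp\Lambda$. Let $\gamma'$ be the taut path with the same endpoints and the same image in $F(\cU)$. Then $r_{S^*}(\gamma)=r_{S^*}(\gamma')$.
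\end{lem}

\begin{proof}
We argue by induction on $m$, the case $m=0$ being trivial. Add to $S$ the classes of the letters within $2b$ of a special vertex of $\Lambda$. By (X1), the paths of $\cX$ of length at most $2b$ that use only these classes form boundedly many orbits. Add the classes occurring in the standard paths with the same endpoints, and call the result $S_1$.

Delete closed subpaths from $\gamma$ until it has no backtracks and its surviving letters form a reduced word. This does not increase the number of illegal turns. The word is read along a reduced loop of $\Lambda$. Every arc of $\Lambda$ is crossed by a member of $\Xi$, so we may replace each passage of $\gamma$ through an arc, from first letter to last, by a subpath of a member of $\Xi$.

An illegal turn that remains lies over a special vertex. Remove it by applying Lemma \ref{thin}(1) to the maximal standard subpaths on either side. This lowers the number of illegal turns and does not change $r_{S_1}(\gamma)$. Now apply the induction hypothesis to the stage generated by $\Lambda$ and $S_1$.
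\end{proof}

A \emph{piece} is a subword of some $r_S(\xi)$ between two positions with special images in $\Lambda$. A \emph{$c$-tiled family} is a set of pieces, each cut into non-empty subwords called \emph{tiles}, such that the tiles spell at most $c$ words up to translation and inversion.

\begin{lem}\label{absorb}
Given a stage $(\Lambda,S)$ and an integer $c$, there are a stage $(\Lambda^+,S)$ above it and a set $S^+$ of classes, both of size bounded in terms of $c$ and the size of $(\Lambda,S)$, with the following properties. The special vertices of $\Lambda$ map to the base vertex of $\Lambda^+$. For every $c$-tiled family whose longest tile has length $l$,
\begin{enumerate}
\item if $l=1$, all half-edges in the family have their class in $S^+$;
\item two tiles of length $l$ that spell the same word have the same image in $\Lambda^+$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), take the classes on those arcs that carry at most $c$ orbits of letters.

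The \emph{support} of a family is the union of the orbits of arcs that it crosses. There are boundedly many supports. For each, choose a $c$-tiled family whose longest tile is as short as possible. Let $\Lambda_1$ be the stage generated by the rose on the words of these tiles and of the arcs of $\Lambda$.

Consider now any family as in the statement. The image of its support in $\Lambda_1$ is a union of arcs, and is covered by at most $c$ orbits of loops of length at most $l$. So its tiles meet only arcs of $\Lambda_1$ of length at most $cl$.

Equivariantly cut each arc of $\Lambda_1$, of length $a$ say, into boundedly many \emph{bits} of length at most $\max(1,a/8c)$, and choose a middle edge in each bit. Two tiles as in (2) give reduced paths in $\Lambda_1$, which we traverse simultaneously. They meet only bits of length at most $\max(1,l/8)$.

We claim that one path crosses an entire bit $\beta$ and that, as it crosses the middle edge of $\beta$, the other is in a bit $\beta'$ with $|\beta'|\leq2|\beta|$. This is clear if $l<16$. Otherwise, start with the bit in the middle of the first path, and replace $\beta$ by $\beta'$, exchanging the paths, as long as $|\beta'|>2|\beta|$. The bits encountered overlap successively in time and have total length at most $l/4$, so they are crossed entirely. This proves the claim.

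Starting with the middle edge of $\beta$, in one of the two directions, the paths stay in $\beta$ and $\beta'$ for $\lceil\min(|\beta|,|\beta'|)/2\rceil$ edges. Let $\mu$ be the word read there. There are boundedly many possibilities for $\mu$ up to translation, and $|\beta'|\leq4|\mu|$.

Fix $\mu$ and an oriented bit $\beta'$ with $|\beta'|\leq4|\mu|$. List the vertices of $\beta'$ at which an occurrence of a translate of $\mu$ begins. At most $16$ of the distances between consecutive ones exceed $|\mu|/4$. Let $s_t$ be the orbit of the subword of $\mu$ of length $\lceil|\mu|/2\rceil$ that starts at $t$, for $0\leq t\leq\lfloor|\mu|/2\rfloor$. Every distance $d\leq|\mu|/4$ is a period of the sequence $(s_t)$. By the theorem of Fine and Wilf \cite{FW65}, it is a multiple of the least period $d_0$. The word between the two vertices is therefore a product of translates of the prefix of $\mu$ of length $d_0$.

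It follows that there is a bounded list of words with the following property: every end of a bit, every end of a middle edge, and every listed vertex is reached from $*$ by reading a product of translates of these words and their inverses. We include the words of the bits in this list, and let $\Lambda^+$ be the stage generated by the corresponding rose. In $\Lambda^+$, our two paths pass through $*$ at the same time. They spell the same word and $\Lambda^+$ is folded, so they coincide.
\end{proof}

\subsection{Decorations}\label{deco}
Let $S'$ be a set of classes, and let $K'$ be a folded graph with $r_{S'}(\tilde x)$ in $\gp{K'}$. Reading $f_{S'}(x)$ in $K'$ gives a tuple $x'$ in $G[\cE(K')]$. We locate an edge carrying $z\in\cU$ at $z^\pm$. We locate an edge carrying a half-edge $a$ by placing both its ends at the vertex of $a$.

By (S1), the paths $\tilde x'$ are obtained from $\tilde x$ in two steps. The letters of $\cU$ are \emph{renamed}. Each half-edge $a$ with class outside $S'$ is replaced by $\varepsilon a$, where the \emph{inserted} letter $\varepsilon$ is the corresponding edge of $K'$. We call this a \emph{decoration} of $x$.

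A stage $(\Lambda,S)$ is \emph{below} the decoration if $S\subset S'$ and $r_{S'}\gp\Lambda\subset\gp{K'}$. The change made to a letter then depends only on its image in $\Lambda$. Subdividing and relabelling $\Lambda$ accordingly gives a folded graph $\Lambda^d$. We also allow the \emph{trivial} decoration $x'=x$, for which every stage is below and $\Lambda^d=\Lambda$.

\begin{lem}\label{split}
Given a stage $(\Lambda,S)$ and an integer $c$, there is a stage $(\Lambda^\sharp,S^\sharp)$ above it, of size bounded in terms of $c$ and the size of $(\Lambda,S)$, with the following property. Take any decoration with $(\Lambda^\sharp,S^\sharp)$ below it, any set $T$ of at most $c$ classes, and any folded graph $J$ with $\kappa(J)\leq c$ and $r_T\gp{\Lambda^d}\subset\gp J$.

Cut $J$ at its special vertices and at the images of those of $\Lambda$, and regard the resulting arcs as edges. Then boundedly many slides, replacing arcs $e_1,\dots,e_m$ in turn by edges $\sigma_1,\dots,\sigma_m$, give a graph $J'$ such that the following hold.
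\begin{enumerate}
\item Each $\sigma_k$ is parallel to the image in $J$ of a subword of some $r_S(\xi)$, whose image in $\Lambda^\sharp$ is a loop at $*$. We call this undecorated subword the \emph{plain word} of $\sigma_k$.
\item The orbits of the $\sigma_k$ form a subgraph $A$. When $A$ is labelled by plain words, $r_T\gp\Lambda\subset r_T\gp A$.
\item The loops of $J'$ that represent $x'$ lie in $A$, and their plain words agree with $\tilde x$ after killing $S^\sharp$.
\end{enumerate}
\end{lem}

\begin{proof}
Call the vertices at which $J$ is cut \emph{marked}. Let $c_1$ be $2c$ plus a bound on the number of orbits of the resulting arcs. Apply Lemma \ref{absorb} repeatedly with the constant $c_1$, putting $\Lambda^0=\Lambda$ and $\Lambda^{k+1}=(\Lambda^k)^+$. Let $\Lambda^\sharp=\Lambda^{c_1+1}$, and let $S^\sharp$ be the union of $S$ and all the sets $S^+$ obtained. These choices do not depend on $J$, on $T$ or on the decoration.

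A \emph{$k$-cut} is a position whose image is marked in $J$ and special in $\Lambda^k$. Every $k$-cut is a $(k+1)$-cut. The $k$-cuts divide the words $r_S(\xi)$ into \emph{$k$-segments}. We construct invariant families $Z_k$ of $k$-segments, starting with the family $Z_0$ of all $0$-segments.

A \emph{passage} through an arc of $J$ is a subword of a decorated word that crosses this arc, from its first letter to its last. By Lemma \ref{taut}(1), all passages through one arc spell the same word, including the letters killed by $T$. Thus $Z_k$ is $c_1$-tiled by the passages with their decoration removed (we discard empty ones), and by the single letters killed by $T$ that lie over marked vertices.

If there is no tile of the first kind, we stop. By Lemma \ref{absorb}(1), all letters of $Z_k$ then have their class in $T\cap S^\sharp$. They carry no inserted letter, so the segments of $Z_k$ map to points of $J$.

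Otherwise, take a longest tile of the first kind, and let $e=e_{k+1}$ be its arc. By Lemma \ref{absorb}(2), all passages through $e$ in $Z_k$ have the same image in $(\Lambda^{k+1})^d$. We claim that the $(k+1)$-segments containing them have the same images in both graphs, with these passages aligned. To see this, extend two such passages letter by letter.
\begin{itemize}
\item At a regular vertex of $(\Lambda^{k+1})^d$, the next letter is determined by that graph.
\item At an unmarked vertex of $J$, we are inside a passage, which determines the next letter.
\end{itemize}
Both graphs are folded, so the images agree until a $(k+1)$-cut is reached. This proves the claim. Let $\sigma_{k+1}$ be the common image in $J$. It is fixed by $G_e$, and so is its plain word.

The path $\sigma_{k+1}$ crosses the orbit $Ge$ only once. Indeed, suppose that it also crosses $ge^{\pm1}$, and apply the claim to its translate by $g^{-1}$. With the positive sign, two passages at different places would be aligned, which is absurd. With the negative sign, $g$ reverses both images of the segment. Their middle vertices are then special, so the middle of the segment is a $(k+1)$-cut, which is again absurd.

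Let $Z_{k+1}$ consist of the $(k+1)$-segments in $Z_k$ that avoid $Ge$. Each step uses a new orbit of arcs, so we stop after $m\leq c_1$ steps. We have $\sigma_k=h_ke_kh_k'$, where $h_k$ and $h_k'$ avoid $Ge_1,\dots,Ge_k$. Hence the slides can be performed in order.

Every word $r_S(\xi)$ is now a product of translates of plain words and their inverses, and of segments of $Z_m$. All cuts used map to the base vertex of $\Lambda^\sharp$. This gives (1) and (3), and shows that $A$ is connected. Finally, two crossings of one arc of $\Lambda$ begin and end at $0$-cuts, and have the same images in $J$ and in every $\Lambda^k$. They are therefore decomposed in the same way. This defines a map from $\Lambda$ to $A$ that preserves words after killing $T$, which gives (2).
\end{proof}

In the situation of the lemma, put $E_J=J'/A$. Its edges are the remaining arcs of $J$, and they keep their words. Let $(\Lambda',S'')$ be a stage above $(\Lambda^\sharp,S^\sharp)$ and below the decoration. Sending each $\sigma_k$ to its loop defines a homomorphism
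\begin{equation}\label{push}
\pi_1(J)=\pi_1(J')\longrightarrow\pi_1((\Lambda')^d\vee E_J).
\end{equation}
It preserves words after killing $S''\cup T$, and sends the loops of $x'$ in $J$ to the loops of $x'$ in $(\Lambda')^d$.

\subsection{A stabilisation argument}\label{hier}
Fix a non-principal ultrafilter $\omega$ on $\mathbb N$ and a sequence of tuples $x_\nu$ in $G[\cU_\nu]$, all of the same length. All objects now depend on $\nu$, which we omit, and each assertion is meant for $\omega$-almost every $\nu$. An object is \emph{bounded} if its size, complexity or cardinality is bounded independently of $\nu$. A bounded complexity is almost surely constant, and every non-empty set of such constants has a least element.

Choose bounded stages $(\Lambda_j,S_j)$, for $j\geq1$, with the following properties.
\begin{itemize}
\item[(H1)] The stage $(\Lambda_{j+1},S_{j+1})$ is above the stage $(\Lambda_j^\sharp,S_j^\sharp)$ given by Lemma \ref{split} for $c=\lceil\kappa(\Lambda_j)\rceil+j$.
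\item[(H2)] If a half-edge is the first or last letter of an arc of $\Lambda_j$, its class is in $S_{j+1}$.
\item[(H3)] No bounded stage above $(\Lambda_j,S_j)$ has smaller complexity.
\end{itemize}
To do so, start by folding the rose on $\tilde x$. At each step, first arrange (H1) and (H2), and then pass to a bounded stage of least complexity above the one obtained.

\begin{prop}\label{key}
Fix a decoration with every $(\Lambda_j,S_j)$ below it, a bounded labelled graph $K$, and a bounded set $T$ of classes. For every large enough $i$, there is a folded graph $J$ to which Lemma \ref{split} applies at $(\Lambda_i,S_i)$, with the constant of (H1), such that $r_{S_i\cup T}\gp K\subset\gp J$ and the following hold.
\begin{enumerate}
\item The map $\pi_1(\Lambda_i^d)\to\pi_1(J)$ induced by $r_T$ is faithful.
\item For every $j>i$, folding $r_{S_j\cup T}(\Lambda_j^d\vee E_J)$ is faithful.
\item For every bounded $T'\supset S_i\cup T$, no non-trivial loop of $A$ has its plain word killed by $r_{T'}$.
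\end{enumerate}
\end{prop}

\begin{proof}
Call a bounded labelled graph $E$ a \emph{complement at level $i$} if
\[r_{S_i\cup T}\gp K\subset r_{S_i\cup T}\gp{\Lambda_i^d\vee E}.\]
It is then a complement at all higher levels. The graph $K$ is a complement. Choose $E$ of least complexity among the complements at all levels. Let $i$ be at least its level, $\kappa(E)$ and $|T|$. Let $J$ be obtained by folding $r_{S_i\cup T}(\Lambda_i^d\vee E)$.

Lemma \ref{split} applies to $J$. By \eqref{push}, the graph $E_J$ is a complement at level $i+1$. For bounded $T'\supset S_i\cup T$, the stage generated by $A$ and $T'$ is above $(\Lambda_i,S_i)$. So (H3) gives $\kappa(A)\geq\kappa(\Lambda_i)$. Therefore
\[\kappa(E)\leq\kappa(E_J)=\kappa(J)-\kappa(A)\leq\kappa(\Lambda_i)+\kappa(E)-\kappa(A)\leq\kappa(E),\]
and equality holds throughout. By Lemma \ref{fold}, the folding that produced $J$ is faithful. This gives (1).

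The complement $E_J$ also has least complexity, so the same reasoning applies to it at every level $j>i$. This gives (2). Finally $\kappa(A)=\kappa(\Lambda_i)$, so by (H3) folding $r_{T'}A$ cannot lower the complexity. It is therefore faithful, hence injective. This gives (3).
\end{proof}

\section{Every formula has bounded certificates}

\begin{de}
Let $u$ be a tuple in $G[\cU]$, and let $\varphi$ be a formula. A \emph{certificate} for $(\varphi,u)$ consists of a finite set $S$ of classes and a labelled graph $K$, with $r_S(\tilde u)$ in $\gp K$, such that
\[J\models\varphi(f_{S'}(u))\quad\Longleftrightarrow\quad{}\models\varphi(u)\]
for every set of classes $S'\supset S$ and every folded graph $J$ over $\cU\sqcup\cW$ with $r_{S'}\gp K\subset\gp J$. Its \emph{size} is $|S|+\kappa(K)$.
\end{de}

\begin{te}\label{cert}
For every formula $\varphi$ there is a number $N$ such that, for every located alphabet $\cU$ and every tuple $u$ in $G[\cU]$, the pair $(\varphi,u)$ has a certificate of size at most $N$.
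\end{te}

\begin{proof}
We argue by induction on the formula. For an equation $W(u)=1$, Lemma \ref{taut}(2) gives a bounded set $S$ with $W(f_S(u))=f_S(W(u))$. For every $S'\supset S$, the equation then holds for $f_{S'}(u)$ if and only if it holds for $u$. So we may take for $K$ the rose on $r_S(\tilde u)$. A certificate for a formula is also one for its negation. For a conjunction, take the union of the sets and the wedge of the graphs.

Suppose that the theorem holds for $\varphi(x,y)$ and fails for $\psi(x)=\exists y\,\varphi(x,y)$. Choose tuples $x_\nu$ such that $(\psi,x_\nu)$ has no certificate of size at most $\nu$. We use the conventions and the stages of paragraph \ref{hier}. If $\models\psi(x)$, there is a witness $y$ in $G[\cU]$, and a certificate for $(\varphi,(x,y))$ is one for $(\psi,x)$. Hence $\models\neg\psi(x)$. We shall reach a contradiction by constructing a witness.

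\smallskip
\emph{Step 1: a witness over every stage.} Let $j(\nu)$ tend to infinity along $\omega$, slowly enough that the stage of index $j(\nu)$ has size at most $\nu$ and is above all the previous ones. This stage is not a certificate. So there is a decoration $x'$ of $x$, with every $(\Lambda_j,S_j)$ below it, such that $\models\psi(x')$. Choose a witness $y$, and a bounded certificate $(T,K)$ for $(\varphi,(x',y))$.

Apply Proposition \ref{key} to $K$ and $T$. Since $T$ is bounded, we may take $i$ so large that
\begin{equation}\label{gap}
T\cap S_{i+2}\subset S_{i+1}.
\end{equation}
We obtain $J$, $J'$, $A$ and $E=E_J$. For $j>i$, let $u_j$ be the image of $f_{S_i\cup T}(x',y)$ in $\pi_1(\Lambda_j^d\vee E)\rtimes G$ under \eqref{push}. The certificate applies to the graph obtained by folding $r_{S_j\cup T}(\Lambda_j^d\vee E)$, and this folding is faithful. After undoing the subdivision of $\Lambda_j$, we get
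\begin{equation}\label{true}
\Lambda_j\vee E\models\varphi(u_j)\qquad\text{for every }j>i.
\end{equation}

\smallskip
\emph{Step 2: the shape of this witness.} Write $y$ as a reduced loop in $J'$. It alternates edges of $E$ with possibly empty paths in $A$, which we call \emph{runs}. Each edge $e$ of $E$ carries a non-empty word. Let $e^-$ be the origin of its first letter and $e^+$ the terminus of its last letter. If one of these points is the midpoint of a half-edge, use the vertex of that half-edge instead. This locates the alphabet $\cE(E)$. Let $T'$ consist of $S_{i+1}$, of $T$, and of the classes of these first and last letters.

We claim that each run is represented by a path over $\cU\sqcup\cW$ with boundedly many illegal turns. This path goes from the terminal location of the preceding edge to the initial location of the following one, and it agrees with the plain word of the run after killing $T'$. For the first and last runs, the missing location is the corresponding end of $\tilde y$.

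In the universal cover of $J$, the loop $y$ lifts to a geodesic, which we say has depth $0$. A lift of a translate of some $\sigma_l$ has depth at most $k$ if it shares an arc with a geodesic of depth at most $k-1$. The $k$th slide replaces each occurrence of $e_k$ by $h_k^{-1}\sigma_k(h_k')^{-1}$, and likewise for translates. By induction on $k$, after $k$ slides every edge of the loop $y$ lifts into a geodesic of depth at most $k$.

Each of these geodesics comes from a subpath of $\tilde y$ or of a translate of $\tilde x'$. When two geodesics share an arc, the two subpaths share its letters, and we can pass from one to the other there. So the last letter before a run is joined to the first letter after it by a path $\gamma$ made of at most $2m+1$ such subpaths. After killing $S_i\cup T$, this path represents the word of the run in $J$.

Now kill $S_{i+1}\cup T$, and delete closed subpaths of $\gamma$ until its surviving letters form a reduced word. The path is still made of at most $2m+1$ subpaths, and its word belongs to $r_T\gp{\Lambda_{i+1}^d}$. By (H2) and \eqref{gap}, the first and last letters of the arcs of $\Lambda_{i+1}$ are not killed by $T$, and they carry no inserted letter. Hence both $\Lambda_{i+1}$ and $\Lambda_{i+1}^d$ remain folded when the edges killed by $T$ are contracted. Moreover, all inserted letters of $\gamma$ lie strictly inside its crossings of arcs.

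Replace each such crossing by a subpath of a member of $\Xi$ that crosses the same arc. The result is a path over $\cU\sqcup\cW$. Its turns inside crossings are legal. Its other turns are turns of $\gamma$ up to renaming, and renaming creates no backtrack, because the undecorated graph is folded. So it has at most $2m$ illegal turns. Adding at most one half-edge at each end proves the claim.

\smallskip
\emph{Step 3: a witness for $x$.} In the loop $y$ of $J'$, replace each run by the image of its plain word in $F(\cU)$, and keep the edges of $E$ and the coordinate in $G$. This defines $y^*\in G[\cU\sqcup\cE(E)]$.

Apply Lemma \ref{straight} to the stage generated by $\Lambda_{i+1}$ and $T'$. We get a bounded set $S^*\supset T'$ such that, after killing $S^*$, the plain word of each run agrees with the corresponding taut path. The concatenation of these taut paths and of the edges of $E$ is taut. Indeed, a run between $e$ and $e^{-1}$ is a non-trivial loop of $A$, so its taut path is non-trivial by Proposition \ref{key}(3). Thus $f_{S^*}(y^*)$ is obtained from the loop $y$ by replacing each run by its plain word and killing $S^*$.

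Let $(T_1,K_1)$ be a bounded certificate for $(\varphi,(x,y^*))$. Let $R$ be the rose on the letters $\cE(E)$. Apply Proposition \ref{key} again, now with the trivial decoration, the graph $K_1\vee R$ and the set $T_2=T_1\cup S^*$. For some $j>i$, we obtain a folded graph $J_1$ to which the certificate applies, such that $\pi_1(\Lambda_j)\to\pi_1(J_1)$ is faithful.

Each letter of $\cE(E)$ is carried by a loop at the base vertex of $J_1$, with the same stabiliser, and the image of $\pi_1(\Lambda_j)$ does not use these loops. So $\pi_1(\Lambda_j\vee R)\to\pi_1(J_1)$ is faithful too. The graphs $\Lambda_j\vee E$ and $\Lambda_j\vee R$ have the same edges, so \eqref{true} also holds in the latter. By the description of $f_{S^*}(y^*)$, the image of $u_j$ in $J_1$ is $f_{S_j\cup T_2}(x,y^*)$. Therefore
\[J_1\models\varphi(f_{S_j\cup T_2}(x,y^*)),\]
and the certificate gives $\models\varphi(x,y^*)$. This contradicts $\models\neg\psi(x)$.
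\end{proof}

\section{Proofs of the main results}

\subsection{Removing the free letters}
In this paragraph, $\cZ$ is an alphabet with finitely many orbits, and $z$ runs over a fixed set of orbit representatives.

\begin{lem}\label{recognise}
Given $\varphi$ and $\cZ$, every large enough integer $N$ has the following property. Let $u$ be a tuple in $G[\cZ]$, let $v$ be a tuple in $G[\cU]$, and let $S'$ be a set of classes. Suppose that $f_{S'}(v)$ is the image of $u$ under a homomorphism that fixes $G$ and sends each $z$ to $\tau_zt_z$, where
\begin{enumerate}
\item $t_z\in Z(G_z)$, and $\tau_z$ is a word fixed by $G_z$ which stays reduced when any classes are deleted;
\item each $\tau_z$ is a concatenation of $N$ non-empty blocks, and no class and no orbit of $\cU$ occurs in two blocks, for the same or for different $z$;
\item the stabilisers of the last letter of a block of $\tau_z$ and of the first letter of the next block intersect in $G_z$.
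\end{enumerate}
Then $\models\varphi(u)$ if and only if $\models\varphi(v)$.
\end{lem}

\begin{proof}
Take a certificate $(S,K)$ for $(\varphi,v)$ from Theorem \ref{cert}. Wedge $K$ with the rose on the $\tau_z$, kill $S\cup S'$, and fold. The resulting graph $J$ has complexity bounded independently of $N$. So only boundedly many blocks contain a letter that is killed by $S$ or is the first or last letter of an arc of $J$.

For large $N$, each $\tau_z$ has two consecutive blocks containing no such letter. Let $a,a'$ be the letters where they meet, and let $\varepsilon_z$ be the edge along which $a$ is read in the loop $\tau_z$. The next vertex is regular, so (3) shows that $\varepsilon_z$ has stabiliser $G_z$. Every crossing of a translate of $\varepsilon_z$ is next to a translate of $a'$. By (2), the loops $\tau_{z'}$ therefore cross the orbit of $\varepsilon_z$ exactly once in total.

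Consequently, sending each $\varepsilon_z$ to the loop $\tau_z$ defines an equivariant automorphism of $F(\cE(J))$. Also, $z\mapsto zt_z$ defines an automorphism of $G[\cZ]$. So $\models\varphi(u)$ is equivalent to $J\models\varphi(f_{S\cup S'}(v))$, and hence to $\models\varphi(v)$.
\end{proof}

\begin{prop}\label{retract}
For every formula $\varphi$ and every tuple $u$ in $G[\cZ]$, there is a retraction $\rho:G[\cZ]\to G$ such that $\models\varphi(u)$ if and only if $\models\varphi(\rho(u))$. If the entries of $u$ have reduced forms $g_0z_1^{\pm1}g_1\cdots z_k^{\pm1}g_k$ with all $g_j$ in a set $Y$, then $\rho$ can be chosen with $\|\rho(u)\|$ bounded in terms of $\varphi$, $\cZ$ and $\|Y\|$.
\end{prop}

\begin{proof}
If $G_z$ is not a vertex stabiliser of $\cX$, it is the intersection of two strictly larger members $C_1,C_2$ of $\cC$. Otherwise put $C_1=C_2=G_z$. Replace each $z$ by a long product of new letters with stabilisers alternately $C_1$ and $C_2$. By Lemma \ref{recognise}, with all classes killed, this preserves the truth of $\varphi$. The coefficients of the reduced forms stay in $Y\cup\{1\}$. After at most $n$ rounds, we may assume that each $G_z$ is the stabiliser of a vertex $p_z$.

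Call the paths $[p_z,hp_z]$, $h\in H_{p_z}$, \emph{blocks}. They have bounded length, and by (X1) only finitely many of them have all their edges in a given finite set of classes. By the sunflower lemma, we may shrink $H_{p_z}$ to an infinite set such that every class occurs in all its blocks or in at most one. We may also assume that each block has a class of the second kind; choose one and call it \emph{private}.

We shall put $\rho(z)=t_z$, where $t_z$ is a product of $N+2M$ elements of $H_{p_z}$, with $M=2b+2$ and $N$ as in Lemma \ref{recognise}. By (X2) and (X3), the path $[p_z,t_zp_z]$ is the concatenation of translates of the corresponding blocks. The first $M$ and the last $M$ blocks are \emph{outer}, and the others are \emph{inner}.

An entry $u'$ of $u$ then gives a path from $o$ to $\rho(u')o$. It alternates translates of the paths $[p_z,t_zp_z]^{\pm1}$ with \emph{gaps}, which are translates of paths $[p,g_jq]$ with $p,q$ among $o$ and the $p_z$. A \emph{junction} $\gamma\delta\gamma'$ consists of a gap $\delta$ and the $M$ outer blocks on each side, where these exist. Up to translation, the junctions do not depend on the inner blocks.

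Choose the blocks one at a time, the outer ones first, so that the private class of each occurs in no other chosen block and in no gap. Require also that the private classes of inner blocks do not occur in the standard paths joining the ends of the junctions. Each choice excludes finitely many blocks.

In a junction, $\gamma$ and $\gamma'$ share edges from at most one private class. Suppose that they share edges from two. Then the junction comes from a subword $z^{\pm1}g_jz^{\mp1}$, and $\gamma'$ is the reverse of $g\gamma$ for the corresponding conjugate $g$ of $g_j$. The segment between the two shared edges lies on both $\gamma$ and $g\gamma$. On this segment, the last edge of the first class and the first edge of the second class are distinguished edges of both paths, so $g$ fixes them. It therefore fixes an endpoint of a block between them. This gives $g_j\in G_z$, contrary to the form being reduced.

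Thus $\gamma$ has at least $2b+1$ edges outside $\delta\cup\gamma'$. By Lemma \ref{thin}(2), the standard path joining the ends of the junction begins with the first edge of $\gamma$. Likewise, it ends with the last edge of $\gamma'$. By (X2), replacing every junction by this standard path gives $[o,\rho(u')o]$.

Let $S'$ consist of all classes other than the private classes of inner blocks, and put $\tau_z=r_{S'}([p_z,t_zp_z])$. Then $f_{S'}(\rho(u))$ is the image of $u$ under $z\mapsto\tau_zt_z$. An element fixing half-edges in two consecutive blocks fixes their common endpoint, whose stabiliser is $G_z$. So Lemma \ref{recognise} applies.

Finally, by (X4), each label of $\rho(u')$ lies in $B$, or is a label of a block, or is a product of labels of the three parts of a junction. This bounds $\|\rho(u)\|$.
\end{proof}

By the Tarski--Vaught test, the proposition gives $G\preceq G[\cV]$. So $\models$ agrees with truth in $G$ on tuples from $G$. When $G$ is free and $P$ is a cyclic free factor, this recovers the elementary equivalence of non-abelian free groups \cite{Sel06,KM06}.

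\subsection{Witnesses with few labels}

\begin{prop}\label{few}
For every formula $\varphi(x,y)$ and every $k$ there is $k'$ with the following property. If $\|x\|\leq k$ and $G\models\exists y\,\varphi(x,y)$, then there is a witness $y$ with $\|y\|\leq k'$.
\end{prop}

\begin{proof}
Take any witness $y$, and a bounded certificate $(S,K)$ for $(\varphi,(x,y))$. Let $S'$ consist of $S$ and the classes occurring in $\tilde x$. This set may be large, but by (X4) its edges have boundedly many labels in total. Fold $r_{S'}K$ to get $J$, and regard the arcs of $J$ as edges. Since $f_{S'}(x)=x$, we get $\models\varphi(x,y_1)$, where $y_1\in G[\cZ]$ is $f_{S'}(y)$ written in the alphabet $\cZ$ of the arcs that it crosses and their translates. There are boundedly many orbits in $\cZ$.

For an arc $z$, let $z^-$ and $z^+$ be the vertices of its first and last half-edges. Consider two consecutive letters $z,z'$ of $y_1$. The standard path from $z^+$ to $(z')^-$ either has all its edges in $S'$, or is the single edge containing the last half-edge of $z$. The corresponding paths at the two ends of $[o,yo]$ have all their edges in $S'$. So the labels of all these paths lie in a set $\Sigma$ of bounded cardinality.

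By (X6), we may choose representatives $z$ with $G_z\in\cC_0$ and $\Lab(o,z^-)\subset B$, and elements $c_z\in Z(G_z)$ with $\Lab(o,c_zz^+)\subset B$. Apply the automorphism $z\mapsto zc_z$, which fixes $x$. Each coefficient $g$ of the resulting reduced form of $y_1$ satisfies $\Lab(o,go)\subset B\Sigma B$. There are finitely many possibilities for $\cZ$ with its representatives, up to isomorphism. Proposition \ref{retract} now gives the required witness.
\end{proof}

\begin{prop}\label{transfer}
Let $\varphi(x,y)$ be a formula, and let $\xi$ be a tuple of words in $k$ variables with coefficients in $G$. There is a finite set $\Delta$ of formulas with parameters in $P$ such that the following holds. Suppose that $s,s'\in P^k$ satisfy the same formulas of $\Delta$ in $P$, and that $W$ is a word in $X$ and the variables such that $W(s)$ is geodesic in $\Cay$. Then
\[G\models\varphi(\xi(s),W(s))\quad\Longleftrightarrow\quad G\models\varphi(\xi(s'),W(s')).\]
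\end{prop}

\begin{proof}
Suppose not. Consider a structure containing $G$, $P$, $X$, the integers, and the finite words, sets and diagrams over them. By compactness and (M3), it has an elementary extension, denoted by stars, containing a counterexample $s,s',W$ for which some automorphism $\alpha$ of $P^*$ fixes $P$ and sends $s$ to $s'$. The word $W$ may have non-standard length. Below, ``finite'' has its standard meaning.

Let $L$ be the set of $g\in G^*$ for which $\|g\|$ is finite. By (X5), these are the elements whose geodesic words contain finitely many distinct letters of $P^*$. By (X4), $L$ is a subgroup, and it contains $G$ and $P^*$. Proposition \ref{few} and the Tarski--Vaught test give $L\preceq G^*$.

If a word $V$ has finitely many distinct $P^*$-letters, applying $\alpha$ to these letters gives a word $\alpha(V)$ of the extension. We shall show that this operation, applied to geodesic words, defines an automorphism of $L$.

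First, if $V$ has finite length and represents $1$, then so does $\alpha(V)$. We use induction on the length. Suppose that two $P^*$-edges of the cycle $V$ lie in one coset. Cyclically we have $V=aUa'U'$, where $U$ and $U'$ represent elements $p,p'\in P^*$ with $apa'p'=1$. The induction hypothesis applies to $Up^{-1}$ and $U'(p')^{-1}$, and the result follows. If there are no two such edges, each $P^*$-letter lies in a $\hat d$-ball of finite radius. It then belongs to $P$, so $\alpha(V)=V$.

Next, let $V_1V_2V_3$ be a geodesic triangle whose sides represent elements of $L$. By hyperbolicity, it can be cut into cycles of uniformly finite length along geodesics joining vertices of its sides. By (X4) and (X5), the $P^*$-letters of all these geodesics lie in one finite set. We may therefore apply $\alpha$ to the whole diagram. Every cycle remains a relation, so $\alpha(V_1)\alpha(V_2)\alpha(V_3)=1$. Hence $\alpha$ induces a well-defined homomorphism $L\to G^*$, and so does $\alpha^{-1}$.

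Finally, $\alpha(V)$ is geodesic if $V$ is. Otherwise, take a shortest prefix $Ua$ of $V$, with last letter $a$, whose image is not geodesic. Both $\alpha(U)$ and $\alpha(a)$ are geodesic and represent elements of $L$. Applying $\alpha^{-1}$ to the geodesic triangle that they span gives a shorter word for $Ua$, which is impossible.

So we obtain an automorphism of $L$. It fixes $G$, agrees with $\alpha$ on $P^*$, and sends $(\xi(s),W(s))$ to $(\xi(s'),W(s'))$. Since $L\preceq G^*$, this contradicts the choice of $s,s',W$.
\end{proof}

\subsection{Elementary embeddings and elementary equivalence}\label{last}

\begin{proof}[Proof of Theorem \ref{main}]
We have $G\ast_HQ=(G\ast_HP)\ast_PQ$, so by Lemma \ref{enlarge} we may assume that $H=P$. The result is trivial if $P$ is finite or equal to $G$, and we exclude these cases. By (M2), $Q\preceq P^*$ for some ultrapower $P^*$ of $P$. Let $G^*$ be the corresponding ultrapower of $G$, and put $G'=G\ast_PQ$.

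The natural map $G'\to G^*$ is injective. Indeed, let $g_0,\dots,g_k\in G\setminus P$ and $q_1,\dots,q_k\in Q\setminus P$. The coordinates of each $q_j$ almost surely avoid any given finite set. Hence the cosets
\[P,\quad g_0P,\quad g_0q_1g_1P,\quad\dots,\quad g_0q_1g_1\cdots q_kg_kP\]
form a chain in almost every coordinate. By (B1), $g_0q_1\cdots q_kg_k\notin P^*$.

Since $G\preceq G^*$, it remains to prove that $G'\preceq G^*$. Let $x=\xi(a)$ be a tuple in $G'$, where $a$ is a tuple in $Q$ and $\xi$ is a tuple of words over $G$. Suppose that $G^*\models\exists y\,\varphi(x,y)$. By (X4) and (X5), the coordinates $x_i=\xi(a_i)$ have $\|x_i\|$ bounded. By Proposition \ref{few} and (X5), almost every $x_i$ has a witness given by a geodesic word $W_i(s_i)$. Here $W_i$ is a word in $X$ and a fixed number of variables, and $s_i$ is a tuple in $P$.

Let $s=(s_i)$, and take $\Delta$ from Proposition \ref{transfer} for the variables of $(a,s)$. As $Q\preceq P^*$, there is a tuple $s'$ in $Q$ such that $(a,s)$ and $(a,s')$ satisfy the same formulas of $\Delta$. Fix one index $i$ for which $W_i(s_i)$ is a witness and $(a_i,s_i)$ satisfies exactly these formulas. Proposition \ref{transfer} gives $G\models\varphi(x_j,W_i(s_j'))$ for almost every $j$. So $W_i(s')\in G'$ is a witness in $G^*$, and the Tarski--Vaught test applies.
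\end{proof}

\begin{proof}[Proof of Corollary \ref{equiv}]
For (1), take by (M1) a common elementary extension $Q$ of $P$ and $P'$ over $H$. Both amalgams are elementary subgroups of $G\ast_HQ$.

For (2), take by (M3) an elementary extension $Q$ of $P$ with an automorphism that fixes $H$ and sends one tuple to the other. This automorphism extends to $G\ast_HQ$ by the identity on $G$, and $G\ast_HP\preceq G\ast_HQ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graphs}]
It is enough to change one vertex group at a time, say from $P$ to $P'$. Let $H\leq P$ be generated by the incident edge groups. The hypothesis identifies $H$ with the corresponding subgroup of $P'$, and shows that $P$ and $P'$ are elementarily equivalent over $H$.

Let $G$ be the fundamental group of the graph of groups in which $P$ is replaced by $H$. The graph and its edge groups are finite, so $G$ is hyperbolic relative to its vertex groups, in the sense of \cite{Osi06}. Hence $H$ is hyperbolically embedded in $G$, by \cite[Proposition 4.28 and Remark 4.26]{DGO17}. The two fundamental groups are $G\ast_HP$ and $G\ast_HP'$, and Corollary \ref{equiv} applies.
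\end{proof}

\end{document}
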